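\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\sur}{\twoheadrightarrow}
\newcommand{\ara}{\operatorname{ara}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fz}{\mathfrak{z}}

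\title{{\Large A Local-Global Principle for Set-Theoretic Generation of Ideals}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength{\parskip}{1ex plus0.5ex}
\maketitle

\noindent{\bf Abstract:~}{\it
For an ideal $I$ of a commutative ring $A$, let $\ara(I)$ be the least number of
elements that generate $I$ up to radical. For every finitely generated ideal $I$
and every $n\geq 1$, we prove
$$
\ara(I_{\fm})\leq n~~{\rm for~all~maximal~ideals}~\fm
\quad\Longrightarrow\quad \ara(I)\leq n+1.
$$
There is no hypothesis on the dimension or the singularities of $A$. In particular,
every local complete intersection of codimension $n$ in an affine scheme is cut out
set-theoretically by $n+1$ equations. This bound is optimal for every $n$.
Murthy asked in 1975 whether $n$ equations suffice in affine space $\BA^d$. Our result
comes within one equation of this in all dimensions and over all fields; the
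earlier general bounds were $d-1$ and $d-2$. We also answer Murthy's question
affirmatively for surfaces in $\BA^d$, $d\geq 6$, over algebraically closed fields
of characteristic zero.
}

\section{Introduction}

All rings in this article are commutative. For a module $M$, the minimal number of
generators is written $\mu(M)$. The {\bf arithmetic rank} $\ara(I)$ of an ideal
$I\subseteq A$ is the least $q$ such that $\sqrt{I}=\sqrt{(f_1,\ldots,f_q)}$ for some
$f_i\in A$. It is the number of equations needed to cut out the closed set $V(I)$.

Our starting point is the work of Mandal and Mishra \cite{MM} on Nori's homotopy
obstructions. For a projective module $P$ of rank $n$ over a noetherian ring $A$,
they study the set $\mathcal{LO}(P)$ of pairs $(I,\omega)$, with $I$ an ideal and
$\omega:P\sur I/I^2$ a surjection. Such an ideal has $n$ generators locally, and the
problem is to produce global equations. Under smoothness hypotheses, and when
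$2n\geq \dim A+3$, they identify the obstruction to lifting $\omega$ to a surjection
$P\sur I$ \cite[\S 4]{MM}. The arguments rest on general position, and they stop
when $\dim A$ is large compared with $n$. One of the oldest problems of the subject
is posed with no such restriction \cite[p.~206]{Mu1}; see \cite{MZ} for a recent
account.

\begin{question}[Murthy]\label{murthy}
Let $k$ be a field, and let $X\subseteq \BA^d_k$ be a local complete intersection
of codimension $n$, for instance a smooth subvariety. Is $X$ the set-theoretic
intersection of $n$ hypersurfaces?
\end{question}

The answer is affirmative for curves, by Ferrand \cite{Fe}, Szpiro and Mohan Kumar
\cite{Mk2}. It is affirmative when the conormal bundle is trivial, by Boraty\'nski
\cite{Bo}. For surfaces, it is known over $\overline{\mathbb F}_p$ \cite{BMS, Da},
and for special classes, such as smooth surfaces birational to a product of curves
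\cite{Mk3}. In higher dimensions much less is known. Every closed subset of
$\BA^d_k$ is defined by $d$ equations \cite{EE, St}. Lyubeznik \cite{Ly1, Ly2} showed
that $d-1$ equations suffice for a local complete intersection of positive dimension.
He also showed that $d-2$ suffice if $2\leq \dim X\leq d-4$ and $k$ is algebraically
closed of positive characteristic. To our knowledge these were the best general
bounds, and no bound depending only on the codimension was available, even for
$n=2$.

The main results of this article are the following. In each of them, $n\geq 1$.

\begin{enumerate}
\item\label{intro1} (See Theorem \ref{main}.) Let $I$ be a finitely generated ideal
of any ring $A$. If $\ara(I_{\fm})\leq n$ for all maximal ideals $\fm\supseteq I$, then
$$
\ara(I)\leq n+1.
$$
Since localization cannot raise the arithmetic rank, this invariant is determined
locally, up to an error of one.

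\item (See Corollary \ref{lci} and Example \ref{sharp}.) If
$(I,\omega)\in\mathcal{LO}(P)$ and $P$ has rank $n$, then $\ara(I)\leq n+1$. In
particular, this holds for all local complete intersection ideals of height $n$.
For each $n$ and each field, the bound is attained by a smooth subvariety of a smooth
affine variety. In the situation of Question \ref{murthy}, the number of equations
needed is always $n$ or $n+1$.

\item (See Theorem \ref{lifting} and Corollary \ref{nori}.) Set-theoretic equations
on a hypersurface section can be lifted, after taking powers and allowing one more
equation. This gives a set-theoretic analogue of Nori's Homotopy Question
\cite[Question 1.1]{MM}, over all noetherian rings and in all ranks.

\item (See Corollaries \ref{opens} and \ref{stein}.) Every affine open subset of a
smooth affine variety is a union of two principal open sets. Every closed
submanifold of codimension $n$ in a Stein manifold is the zero set of $n+1$
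holomorphic functions.

\item\label{intro5} (See Theorem \ref{surfaces}.) Let $k$ be algebraically closed of
characteristic zero, and let $d\geq 6$. Then every local complete intersection
surface in $\BA^d_k$ is a set-theoretic complete intersection.
\end{enumerate}

For example, a smooth subvariety of codimension two in $\BA^{100}_{\mathbb C}$ is cut
out by $3$ equations, where the bounds quoted above give $99$. We do not settle
Question \ref{murthy} in full; Remark \ref{closing} says what is left.

The closest relative of item \ref{intro1} is Mohan Kumar's inequality
$\mu(I)\leq \mu(I/I^2)+1$ \cite{Mk1}. However, $\mu(I/I^2)$ is a global invariant,
and it is unbounded already for invertible ideals. In Forster's estimate
\cite{Fo1}, the passage from local to global generators costs $\dim A$. Item
\ref{intro1} says that, up to radical, it costs at most one.

We indicate the method. Suppose $V(I)$ has $n$ equations on each of $r$ open sets.
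We add these open sets one at a time, and at each stage we keep a whole polynomial
family of columns of length $n+1$. No member of the family has a zero outside $V(I)$,
and the family is monic in a suitable sense. Monicity allows us to let the parameters
have poles along a hypersurface inside the next open set. After clearing denominators,
the family reduces on that hypersurface to the next system of local equations, and
the new family is again monic. The use of monic polynomials, and of substitutions
to clear denominators, goes back to the solution of Serre's problem \cite{Q} and to
\cite{Mk2, Ma}. The determinant in Lemma \ref{perturb} is the one from the proof of
Nakayama's lemma, which is also used to perturb homotopies in \cite[\S 4, \S 6]{MM}.
The proof of item \ref{intro1} quotes none of these results.

For item \ref{intro5} we follow the plan of Ferrand and Lyubeznik: thicken $X$ until
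its conormal module is free, and apply Boraty\'nski's theorem. In positive
characteristic, Frobenius supplies thickenings that change the second Chern class.
We construct a substitute in characteristic zero from pencils of binary cubics,
using Sylvester's apolarity for binary quartics.

The article is arranged as follows. Section \ref{secFound} fixes the local data.
Section \ref{secMonic} constructs the monic families. Section \ref{secMain} deduces
the local-global principle and the lifting theorem, and Section \ref{secLci} gives
the applications. Section \ref{secSurf}, on surfaces, can be read independently.

\section{Local Equations and their Perturbations}\label{secFound}

In this section and the next, $I$ is a finitely generated ideal of a ring $A$,
$n\geq 1$ is an integer, and we assume that $\ara(I_{\fm})\leq n$ for all maximal
ideals $\fm\supseteq I$.

\begin{notations}\label{nota}
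For a column $u$ with entries in a ring, $(u)$ is the ideal generated by the entries,
and $u^{[e]}$ is the column of their $e$-th powers. If $u$ has length $n$ and $c$ is a
scalar, then $(u;c)$ is the column of length $n+1$ obtained by appending $c$.

Let $B$ be an $A$-algebra. A column $v$ over $B$ is {\bf unimodular off $I$} if every
prime ideal of $B$ containing $(v)$ contains $IB$. This property is preserved by
homomorphisms of $A$-algebras. A column $v$ with entries in $I$ is unimodular off $I$
if and only if $\sqrt{(v)}=\sqrt{I}$.
\end{notations}

\begin{lemma}\label{cover}
There are an integer $N\geq 1$, elements $s_1,\ldots,s_r\in A$ generating the unit
ideal, and columns $u_1,\ldots,u_r$ of length $n$ with entries in $I$, such that
$$
s_iI^N\subseteq (u_i)\qquad {\rm for}\quad i=1,\ldots,r.
$$
\end{lemma}

\begin{proof}
For each maximal ideal $\fm$, there is a column $u$ of length $n$ with entries in $I$
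such that $\sqrt{(u)_{\fm}}=\sqrt{I_{\fm}}$. If $\fm\supseteq I$, take the given local
equations, raise them to a power and clear denominators. Otherwise, take one entry
in $I\setminus\fm$. As $I$ is finitely generated, $sI^N\subseteq (u)$ for some
$s\notin\fm$ and some $N\geq 1$. Finitely many of these elements $s$ generate the
unit ideal, and we take the largest of the corresponding $N$.
\end{proof}

\begin{notations}\label{notaY}
Fix data as in Lemma \ref{cover}. Put $J=I^N$, and let $x$ be any column, of length
$m$ say, with $(x)=J$. Let $Y$ be an $n\times m$ matrix of indeterminates. Thus $Yx$
is the generic column of length $n$ with entries in $J$. Let $Z_1,\ldots,Z_r$ be further
indeterminates. The symbol $\deg$ always means {\it total degree in the entries of $Y$}.
The degree of a column or a matrix is the largest degree of an entry.
\end{notations}

A system of local equations remains one under perturbation, on a perturbed open set.

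\begin{lemma}\label{perturb}
For $i=1,\ldots,r$, put $U_i=u_i+Yx$. There is $S_i\in A[Y]$ such that
$$
S_i(0)=s_i^{n+1},\qquad \deg S_i\leq n,\qquad S_iJ\subseteq (U_i).
$$
\end{lemma}

\begin{proof}
We drop the index $i$. There is an $m\times n$ matrix $B$ over $A$ with $sx=Bu$. Hence
$$
sU=(s1_n+YB)\,u.
$$
Let $\Delta=\det(s1_n+YB)$. Multiplying by the adjugate matrix, we see that the entries
of $\Delta u$ lie in $(U)$. Put $S=s\Delta$. Then $Sx=B\Delta u$ has entries in $(U)$.
The other two assertions are clear.
\end{proof}

\section{Monic Families}\label{secMonic}

This section contains the main construction. For $0\leq j\leq r$, write
$$
\Lambda_j=1-\sum_{i=1}^{j}s_i^{n+1}Z_i .
$$

\begin{definition}\label{defMonic}
A {\bf monic family} of level $j$ and degree $D\geq 1$ is a column $v=v(Z,Y)$ of length
$n+1$ over $A[Z_1,\ldots,Z_j,Y]$ with the following properties.
\begin{enumerate}
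\item[(M1)] The column $v$ is unimodular off $I$.
\item[(M2)] The difference $v-\left((Yx)^{[D]};0\right)$ has degree less than $D$.
\item[(M3)] The entries of $v(Z,0)$ lie in the ideal of $A[Z_1,\ldots,Z_j]$ generated by
$I$ and $\Lambda_j$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{monic}
For each $j=0,\ldots,r$, there is a monic family of level $j$.
\end{proposition}

\begin{proof}
Since $\Lambda_0=1$, the column $(Yx;1)$ is a monic family of level $0$ and degree $1$.

Suppose $j\geq 1$, and let $v$ be a monic family of level $j-1$ and degree $D$. Write
$Z'=(Z_1,\ldots,Z_{j-1})$. By (M2), in multi-index notation,
$$
v=\left((Yx)^{[D]};0\right)+\sum_{\alpha,\ |\beta|<D}c_{\alpha\beta}\,
Z'^{\,\alpha}\,Y^{\beta},\qquad c_{\alpha\beta}\in A^{n+1}.
$$
By (M3), there is a column $h$ over $A[Z']$ such that
\begin{equation}\label{eqh}
v(Z',0)\equiv \Lambda_{j-1}\,h \pmod{I}.
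\end{equation}
Choose an integer $M\geq 1$ that exceeds every $|\alpha|$ occurring above and the
total degree of $h$ in $Z'$. Then choose an integer
$$
K>\max\{N,\ nMD\}.
$$
With $U=U_j$ and $S=S_j$ as in Lemma \ref{perturb}, put
$$
\delta=1-Z_jS,\qquad{\rm so~that}\quad \deg\delta\leq n.
$$
The entries of $U^{[K]}$ are polynomials in $Y$ of degree at most $K$, with coefficients
in $I^K\subseteq IJ$. Each coefficient is therefore a combination of the entries of $x$
with multipliers in $I$. This gives an $n\times m$ matrix $H$ with entries in $IA[Y]$
such that
$$
Hx=U^{[K]},\qquad \deg H\leq K.
$$
Define a column over $A[Z_1,\ldots,Z_j,Y]$ by
\begin{equation}\label{eqw}
w=\left(U^{[KD]};0\right)+\sum_{\alpha,\ |\beta|<D}c_{\alpha\beta}\,
Z'^{\,\alpha}\,H^{\beta}\,\delta^{\,M(D-|\beta|)-|\alpha|}.
\end{equation}
Every exponent of $\delta$ here lies between $1$ and $MD$. After inverting $\delta$,
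we have
\begin{equation}\label{eqw2}
w=\delta^{MD}\;v\!\left(\frac{Z'}{\delta},\ \frac{H}{\delta^{M}}\right).
\end{equation}
We check that $w$ is a monic family of level $j$ and degree $KD$.

(M1) Let $\fq$ be a prime ideal of $A[Z_1,\ldots,Z_j,Y]$ that does not contain $I$.
If $\delta\notin\fq$, then (\ref{eqw2}) and (M1) for $v$ show that
$w\not\equiv 0 \pmod{\fq}$. Suppose $\delta\in\fq$. Then $S\notin\fq$. Since
$J\not\subseteq\fq$ and $SJ\subseteq (U)$, we get $U\not\equiv 0\pmod{\fq}$. By
(\ref{eqw}), $w\equiv (U^{[KD]};0)\not\equiv 0\pmod{\fq}$.

(M2) Each term of the sum in (\ref{eqw}) has degree at most
$$
K(D-1)+nMD<KD.
$$
Also $U^{[KD]}-(Yx)^{[KD]}$ has degree less than $KD$, because $U=u_j+Yx$.

(M3) Put $Y=0$ and reduce modulo $I$. Then $U$ and $H$ become zero, and $\delta$ becomes
$\delta_0=1-s_j^{n+1}Z_j$. So
$$
w(Z,0)\equiv\sum_{\alpha}c_{\alpha 0}\,Z'^{\,\alpha}\,\delta_0^{\,MD-|\alpha|}\pmod{I}.
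$$
The right side is the value at $T=\delta_0$ of the polynomial column $T^{MD}v(Z'/T,0)$,
where $T$ is a new indeterminate. By (\ref{eqh}),
$$
T^{MD}v(Z'/T,0)\equiv\Big(T-\sum_{i=1}^{j-1}s_i^{n+1}Z_i\Big)\cdot T^{MD-1}h(Z'/T)
\pmod{I}.
$$
The second factor is polynomial, by the choice of $M$. At $T=\delta_0$, the first factor
equals $\Lambda_j$. This proves (M3) and finishes the induction.
\end{proof}

Specializing the variables $Z_i$ gives the form in which the proposition will be used.

\begin{corollary}\label{global}
There are an integer $D\geq 1$ and a column $v(Y)$ of length $n+1$ over $A[Y]$ such that
$v(Y)$ is unimodular off $I$, the entries of $v(0)$ lie in $I$, and
$v(Y)-\left((Yx)^{[D]};0\right)$ has degree less than $D$.
\end{corollary}

\begin{proof}
Choose $z_i\in A$ with $\sum_{i=1}^r s_i^{n+1}z_i=1$. Substitute $Z_i=z_i$ in a monic
family of level $r$. This sends $\Lambda_r$ to zero.
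\end{proof}

\section{The Local-Global Principle and Lifting}\label{secMain}

We can now prove the principal theorem of this article.

\begin{theorem}\label{main}
Let $A$ be a commutative ring, $I$ a finitely generated ideal, and $n\geq 1$. Suppose
$\ara(I_{\fm})\leq n$ for all maximal ideals $\fm\supseteq I$. Then $\ara(I)\leq n+1$.
\end{theorem}

\begin{proof}
Let $v(Y)$ be as in Corollary \ref{global}. The column $v(0)$ has length $n+1$, has
entries in $I$, and is unimodular off $I$. Hence $\sqrt{(v(0))}=\sqrt{I}$.
\end{proof}

The parameters $Y$ are still at our disposal. They let us prescribe the equations
along a hypersurface, and weaken the local hypothesis there.

\begin{theorem}\label{lifting}
Let $A$ be a commutative ring, $I$ a finitely generated ideal, $t\in A$ and $n\geq 1$.
Suppose $\ara(I_{\fp})\leq n$ for all prime ideals $\fp$ with $t\notin\fp$. Let $g$ be a
column of length $n$ with entries in $I$, such that $I\subseteq\sqrt{(g)+At}$. Then there
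are an integer $e\geq 1$ and a column $f$ of length $n+1$ with entries in $I$, such that
$$
\sqrt{(f)}=\sqrt{I}\qquad{\rm and}\qquad f\equiv\left(g^{[e]};0\right)\pmod{t}.
$$
\end{theorem}

\begin{proof}
Apply Corollary \ref{global} to the ideal $I_t\subseteq A_t$. In (\ref{notaY}), we may
take for $x$ a column over $A$ that generates $I^N$. For large $M$, we can write
$$
v(Y)=\left((Yx)^{[D]};0\right)+t^{1-M}\sum_{|\beta|<D}c_{\beta}Y^{\beta},
$$
where $c_{\beta}\in A^{n+1}$ and $c_0$ has entries in $I$. Choose a matrix $H$ with
entries in $I$ such that $Hx=g^{[N+1]}$. Put $e=(N+1)D$ and
$$
f=\left(g^{[e]};0\right)+\sum_{|\beta|<D}c_{\beta}\,H^{\beta}\,t^{\,M(D-|\beta|-1)+1}.
$$
The entries of $f$ lie in $I$, and the required congruence holds. Let $\fp$ be a prime
ideal not containing $I$. If $t\notin\fp$, then $f=t^{MD}v(H/t^M)$ is nonzero modulo
$\fp$. If $t\in\fp$, then $g$ is nonzero modulo $\fp$, and hence so is $f$.
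\end{proof}

The following is the set-theoretic analogue of the Homotopy Question.

\begin{corollary}\label{nori}
Let $A$ be a noetherian ring and $P$ a projective $A$-module of rank $n\geq 1$. Let
$(\mathcal J,\varphi)\in\mathcal{LO}(P[T])$. Suppose $g_1,\ldots,g_n\in \mathcal J(0)$
generate $\mathcal J(0)$ up to radical. Then $\mathcal J$ is generated up to radical
by $n+1$ of its elements, whose values at $T=0$ are $g_1^e,\ldots,g_n^e,0$ for some
$e\geq 1$.
\end{corollary}

\begin{proof}
By Nakayama's lemma, $\mathcal J$ is locally generated by $n$ elements. Lift the $g_i$
to $\mathcal J$, and apply Theorem \ref{lifting} with $t=T$.
\end{proof}

\section{Local Complete Intersections}\label{secLci}

In this section we list consequences of Theorem \ref{main}, and show that it cannot
be improved.

\begin{corollary}\label{lci}
Let $I$ be an ideal of a noetherian ring $A$, and let $n\geq 1$. Then $\ara(I)\leq n+1$
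in each of the following cases.
\begin{enumerate}
\item There is a surjection $P\sur I/I^2$, with $P$ projective of rank $n$.
\item The ideal $I$ is a local complete intersection of height $n$.
\item The analytic spread of $I_{\fm}$ is at most $n$, for all maximal ideals
$\fm\supseteq I$.
\end{enumerate}
In particular, over any field $k$, a local complete intersection of codimension $n$ in
$\BA^d_k$ is the set-theoretic intersection of $n+1$ hypersurfaces.
\end{corollary}

\begin{proof}
In the first two cases, $\mu(I_{\fm})\leq n$. In the third, the graded ring
$\bigoplus_j I^j/\fm I^j$ has a system of at most $n$ homogeneous parameters, all of the
same degree $e$. Their lifts generate a reduction of $I_{\fm}^e$. So
$\ara(I_{\fm})\leq n$ in all cases, and Theorem \ref{main} applies.
\end{proof}

\begin{example}\label{sharp}
Let $k$ be a field and $n\geq 1$. Consider the universal ring of \cite[\S 2]{MM} and
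its standard ideal:
$$
B=\frac{k[X_1,\ldots,X_n,Y_1,\ldots,Y_n,Z]}{\left(\sum X_iY_i+Z(Z-1)\right)},
\qquad I=(X_1,\ldots,X_n,Z)B.
$$
Then $V(I)\cong\BA^n_k$ has codimension $n$ in the smooth variety $\Spec B$. The Chow
group $CH^n(B)$ is infinite cyclic, generated by $[V(I)]$ (see \cite{Sw}). Suppose
$I=\sqrt{(f_1,\ldots,f_n)}$. The cycle of $B/(f_1,\ldots,f_n)$ is then a positive multiple
of $[V(I)]$. It is also rationally trivial, being a complete intersection. This is a
contradiction, so $\ara(I)=n+1$.
\end{example}

The case $n=1$ of Theorem \ref{main} has the following geometric form.

\begin{corollary}\label{opens}
Let $A$ be a locally factorial noetherian domain, for instance a regular domain. Every
affine open subset of $\Spec A$ equals $D(f)\cup D(g)$ for some $f,g\in A$.
\end{corollary}

\begin{proof}
The complement of a nonempty affine open subset is empty or of pure codimension one.
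Its ideal is therefore locally principal.
\end{proof}

As no noetherian hypothesis was made in Theorem \ref{main}, it also applies to the
analytic version of the problem, for which see \cite{Fo2}.

\begin{corollary}\label{stein}
Let $X$ be a closed complex submanifold of codimension $n\geq 1$ in a connected Stein
manifold $W$. Then $X$ is the common zero set of $n+1$ holomorphic functions on $W$.
\end{corollary}

\begin{proof}
The stalks of the ideal sheaf $\mathcal I$ of $X$ need at most $n$ generators. Hence
$\mathcal I$ is generated by finitely many global sections $x_1,\ldots,x_m$ \cite{Kr}.
For each subset $\Sigma\subseteq\{1,\ldots,m\}$ with at most $n$ elements, let
$\mathcal I_{\Sigma}$ be the ideal sheaf generated by the $x_i$, $i\in\Sigma$. At each point,
some $\mathcal I_{\Sigma}$ agrees with $\mathcal I$. So the coherent ideals
$(\mathcal I_{\Sigma}:\mathcal I)$ add up to $\mathcal O_W$. Put $A=\mathcal O(W)$ and
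$I=\sum Ax_i$. By Cartan's Theorem B, we can write $1=\sum s_{\Sigma}$ with
$s_{\Sigma}\in A$ and $s_{\Sigma}I\subseteq\sum_{i\in\Sigma}Ax_i$. Thus
$\mu(I_{\fm})\leq n$ for every maximal ideal $\fm$ of $A$, and Theorem \ref{main} applies.
\end{proof}

\section{Surfaces}\label{secSurf}

In this section we remove the extra equation for surfaces of codimension at least four.
We fix an algebraically closed field $k$ of characteristic zero, the ring
$A=k[X_1,\ldots,X_d]$, and a radical ideal $\fr\subseteq A$ such that $R=A/\fr$ has pure
dimension two. Symmetric powers are written $S^j$. Let $SK_0(R)\subseteq K_0(R)$ be the
subgroup of classes of rank zero and trivial determinant. We use the following known
results.

\begin{enumerate}
\item[(F1)] (Serre, Bass \cite{Ba}.) Every class in $K_0(R)$ of constant rank at least
$2$ is the class of a projective module. Projective $R$-modules of rank at least $3$
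with the same class are isomorphic.

\item[(F2)] (Murthy and Swan \cite{MS}, Suslin \cite{Su}.) Over an affine $k$-algebra of
dimension two, stably free modules of rank two are free.

\item[(F3)] (Murthy \cite[\S 2]{Mu2}.) The subgroup of $SK_0(R)$ generated by the classes
of smooth closed points is divisible.

\item[(F4)] (Boraty\'nski \cite{Bo}.) If $J$ is an ideal of the polynomial ring $A$, then
$\ara(J)\leq\mu(J/J^2)$, provided $J\neq A$.
\end{enumerate}

By (F1), each $z\in SK_0(R)$ equals $2-[P]$, with $P$ of rank two and trivial determinant.
By Bertini's theorem, the image $\fz$ of a general linear form $P\to R$ is the ideal of a
finite set of smooth points. The Koszul complex gives $z=[R/\fz]$. In particular, (F3)
says that $SK_0(R)$ is divisible.

\subsection{Thickenings}

\begin{definition}\label{defThick}
A projective $R$-module $E$ is {\bf admissible} if there are an ideal $J\subseteq A$ with
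$\sqrt{J}=\fr$ and a surjection $E\sur J/\fr J$.

For projective $R$-modules $E,F$ of the same rank, write $E\leadsto F$ if there are
integers $q\geq e\geq 1$ and a linear map $F\to S^eE$ such that the induced map
$F\otimes S^{q-e}E\to S^qE$ is surjective.
\end{definition}

For example, $L\leadsto L^{\otimes 2}$ for every invertible module $L$. In that case the
next lemma is Ferrand's doubling construction.

\begin{lemma}\label{thick}
If $E\oplus G$ is admissible and $E\leadsto F$, then $F\oplus G$ is admissible.
\end{lemma}

\begin{proof}
Let $E\oplus G\sur J/\fr J$, and let $e,q$ be as in (\ref{defThick}). The kernel of
$A/J^{q+1}\to R$ is nilpotent. So $E,F,G$ lift to projective $A/J^{q+1}$-modules
$E',F',G'$, and the given maps lift to
$$
E'\oplus G'\to J/J^{q+1},\qquad F'\to S^eE'.
$$
By Nakayama's lemma, the first map is surjective, and so is
$F'\otimes S^{q-e}E'\to S^qE'$. Let $J'/J^{q+1}$ be the image of the resulting map
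$F'\oplus G'\to J/J^{q+1}$. The two surjections show that $J^q\subseteq J'\subseteq J$.
Hence $\sqrt{J'}=\fr$ and $J^{q+1}\subseteq \fr J'$. It follows that $F\oplus G$ maps onto
$J'/\fr J'$.
\end{proof}

\subsection{Pencils of Binary Cubics}

Let $E$ be projective of rank two. Call a linear form $\eta:S^4E\to R$ {\bf perfect} if
the bilinear form $(f,g)\mapsto\eta(fg)$ on $S^2E$ is unimodular.

\begin{lemma}\label{apolar}
Suppose $[E]=2+y$ with $y\in SK_0(R)$, and $E$ has a perfect form $\eta$. Then
$E\leadsto F$ for some $F$ with $[F]=2+9y$.
\end{lemma}

\begin{proof}
Let $F$ be the kernel of the map $S^3E\to E^*$ given by $\eta$. This map is surjective.
Otherwise, at some closed point there is a vector $\ell\neq 0$ with
$\eta(\ell\, S^3E)=0$, and $\ell^2$ lies in the radical of the bilinear form. So $F$ is
projective of rank two, and its formation commutes with passage to fibres.

In the fibre at a closed point, the cubics in $F$ have no common linear factor $\ell$.
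Indeed, if $F=\ell Q$, then $Q$ and $\ell E$ are orthogonal planes in the nondegenerate
three-dimensional space $S^2E$, which is impossible. Two coprime binary cubics generate
all quintics. So $F\otimes S^2E\to S^5E$ is surjective, and $E\leadsto F$.

As $\det E$ is trivial, $E^*\cong E$ and $[S^3E]=[E]^3-2[E]$. Since $y$ has rank zero and
is the class of a module of finite length, $y^2=0$. Therefore
$[F]=[E]^3-3[E]=2+9y$.
\end{proof}

We now write down some perfect forms on the free module with basis $e_1,e_2$. For a
matrix $\tau=\begin{pmatrix}p&p'\\ q&q'\end{pmatrix}$ of determinant $1$, define $\xi_{\tau}$
by its values $m_i=\xi_{\tau}(e_1^ie_2^{4-i})$:
$$
(m_0,\ldots,m_4)=\left(1,\ 0,\ pq,\ pq'+p'q,\ p^2q^2+4p'q'\right).
$$
The Gram determinant is $m_2m_4-m_3^2-m_2^3=-(pq'-p'q)^2=-1$. So $\xi_{\tau}$ is perfect.
It does not change when $\tau$ is replaced by $\diag(t,t^{-1})\tau$, for a unit $t$. Put
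$$
\tau(\theta)=\begin{pmatrix}1-\theta&\ \theta^2-\theta-\frac12\\[2pt]
1+\theta&\ \frac12-\theta-\theta^2\end{pmatrix}.
$$
This matrix has determinant $1$, and the corresponding values are
$$
(m_0,\ldots,m_4)=\left(1,\ 0,\ 1-\theta^2,\ 2\theta^3-3\theta,\ 6\theta^2-3\theta^4\right).
$$
They satisfy $m_{i+3}+3\theta m_{i+2}+3\theta^2m_{i+1}+\theta^3m_i=0$ for $i=0,1$. That is,
\begin{equation}\label{cube}
\xi_{\tau(\theta)}\left((e_1+\theta e_2)^3e_i\right)=0\qquad{\rm for}\quad i=1,2.
\end{equation}
Fix $\rho\in\Qbar\subseteq k$ with $\rho^2=3/2$, and put $\lambda=(1-\rho)/(1+\rho)$. The
rows of $\tau(\pm\rho)$ are $(1\mp\rho)(1,1)$ and $(1\pm\rho)(1,-1)$. Hence
\begin{equation}\label{node}
\tau(\theta)=\diag(t,t^{-1})\,\tau(-\theta)\qquad{\rm for}\quad
(\theta,t)=(\rho,\lambda),\ (-\rho,\lambda^{-1}),\ (0,1).
\end{equation}

We also need a standard consequence of cancellation.

\begin{lemma}\label{liftSL2}
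Let $\fa$ be an ideal of $R$. A matrix $\sigma\in SL_2(R/\fa)$ whose class in $K_1(R/\fa)$
is trivial lifts to $SL_2(R)$.
\end{lemma}

\begin{proof}
The ring $R\times_{R/\fa}R$ is an affine $k$-algebra of dimension two. Patch two copies of
$R^2$ along $\sigma$ \cite[\S 2]{Mi}. The result is stably free, hence free by (F2). So
$\sigma$ is a product of reductions of matrices in $GL_2(R)$, and it lifts to $GL_2(R)$.
Divide one column of the lift by its determinant.
\end{proof}

The following is the key step for surfaces.

\begin{proposition}\label{perfect}
For every $z\in SK_0(R)$, there is a projective $R$-module $E$ of rank two that has a
perfect form and satisfies $[E]=2-2z$.
\end{proposition}

\begin{proof}
{\it Step 1: two curves.} Write $z=[R/\fz]$, where $\fz$ is the ideal of a finite set of
smooth points. By the Chinese remainder theorem, choose $a\in R$ that vanishes to order
exactly one at these points, and takes both values $0$ and $1$ on every irreducible
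component of $\Spec R$. Then $a$ is a nonzerodivisor, $C=R/aR$ has dimension one, and
$\fz_+=\fz C$ is an invertible ideal of $C$.

Every invertible $C$-module is isomorphic to an ideal comaximal with any given finite set
of closed points. So we can choose invertible ideals $\fz_-\cong\fz_+$ and
$\fz_0\cong\fz_+^{-2}$ of $C$, with $\fz_+,\fz_-,\fz_0$ pairwise comaximal. Their product is
$bC$, for some $b\in R$ that is a nonzerodivisor on $C$. Invertible $C$-modules have finite
projective dimension over $R$. In $K_0(R)$ we have $[C/\fz_-]=[C/\fz_+]=z$ and
$[C/bC]=0$. Therefore
\begin{equation}\label{classZero}
[C/\fz_0]=-2z.
\end{equation}
The artinian ring $\overline R=R/(a^2,b^2)$ is a product of three factors, supported on
$V(\fz_+)$, $V(\fz_-)$, $V(\fz_0)$. Choose $\theta,t\in R$ whose images in these factors are
the constants
\begin{equation}\label{values}
\theta=(\rho,-\rho,0),\qquad t=(\lambda,\lambda^{-1},1).
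\end{equation}

{\it Step 2: we may assume that $t$ is a unit modulo $b$.} The pair $(t,b)$ is unimodular
modulo $a^2$. Complete it to
$\sigma=\begin{pmatrix}t&b\\ c&c'\end{pmatrix}\in SL_2(R/a^2R)$. We compute its class in
$SK_1(R/a^2R)=SK_1(C)$. By the resolution theorem, we may use automorphisms of $C$-modules
of finite projective dimension. The automorphism $\sigma$ of $C^2$ preserves $bC\oplus C$.
It acts there by $\begin{pmatrix}t&1\\ bc&c'\end{pmatrix}\in E_2(C)$, and it acts on the
quotient $C/bC$ by $t$. Hence
$$
[\sigma]=[C/bC,\,t]=[C/\fz_+,\,\lambda]-[C/\fz_-,\,\lambda]
=[\fz_-,\,\lambda]-[\fz_+,\,\lambda]=0.
$$
By Lemma \ref{liftSL2}, $\sigma$ lifts to $SL_2(R)$. Replace $(t,b)$ by the first row of a
lift. This changes nothing modulo $a^2$, so Step 1 remains valid. Note that $V(a,b)$ is
finite, while $V(a)$ contains a curve on every component of $\Spec R$. So $b$ is a
nonzerodivisor on $R$. Since $a,b$ is a regular sequence, $(a^i)\cap(b^i)=(a^ib^i)$ for
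$i=1,2$.

{\it Step 3: a form on $R^2$.} By (\ref{node}) and (\ref{values}), the matrices
$$
\tau(\theta)\in SL_2(R/a^2R),\qquad \diag(t,t^{-1})\,\tau(-\theta)\in SL_2(R/b^2R)
$$
agree over $\overline R$. So they patch to $\sigma'\in SL_2(R/a^2b^2R)$. This matrix is the
image of a matrix in $SL_2(B)$, given by the same formulas, where
$$
B=\Qbar[\Theta]\times_{\Qbar^{\,3}}\Qbar[\Theta,T,T^{-1}].
$$
Here the maps to $\Qbar^{\,3}$ send $\Theta$ and $T$ to the triples (\ref{values}), and
both are surjective. By \cite[Theorem 6.4]{Mi}, there is an exact sequence
$$
K_2(\Qbar)^3\longrightarrow K_1(B)\longrightarrow
K_1(\Qbar[\Theta])\oplus K_1(\Qbar[\Theta,T,T^{-1}]).
$$
The group $K_2(\Qbar)$ is torsion \cite{Ga} and uniquely divisible \cite{BT}, hence zero.
The two rings on the right have trivial $SK_1$. So $SK_1(B)=0$, and by Lemma \ref{liftSL2},
$\sigma'$ lifts to $\tau\in SL_2(R)$. Put $\xi=\xi_{\tau}$, $\ell_1=e_1+\theta e_2$ and
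$\ell_2=e_1-\theta e_2$. Then $\xi$ is perfect, and (\ref{cube}) gives
\begin{equation}\label{divis}
\xi(\ell_1^3\,w)\in (a^2),\qquad \xi(\ell_2^3\,w)\in (b^2)\qquad{\rm for~all}\quad w\in R^2.
\end{equation}

{\it Step 4: the module $E$.} Define
$$
E=(R\ell_1+aR^2)\cap(R\ell_2+bR^2)\subseteq R^2.
$$
We claim that $E$ is locally free, that the inclusion $E\subseteq R^2$ has determinant
$ab$ locally up to a unit, and that $\xi(S^4E)\subseteq(a^2b^2)$. Localize at a maximal
ideal $\fm$.

Suppose $\fm\in V(\fz_+)\cup V(\fz_-)$. Then $\theta$ is a unit, so $\ell_1,\ell_2$ is a basis
of $R^2$, and $b\ell_1,a\ell_2$ is a basis of $E$. By (\ref{divis}), each element
$b^ia^{4-i}\xi(\ell_1^i\ell_2^{4-i})$ lies in $(a^2b^2)$.

At any other $\fm$, there is a vector $\ell\in e_1+Re_2$ congruent to $\ell_1$ modulo $a^2$
and to $\ell_2$ modulo $b^2$. This is because $\ell_1-\ell_2=2\theta e_2$, and
$\theta\in(a^2,b^2)$ locally at $\fm$. Then $\ell,\ abe_2$ is a basis of $E$. By
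(\ref{divis}), $\xi(\ell^3w)\in(a^2b^2)$ for all $w$. So each element
$\xi(\ell^i(abe_2)^{4-i})$ lies in $(a^2b^2)$. The claim follows.

We can thus define $\eta=\xi/(ab)^2$ on $S^4E$. Locally, the inclusion of $S^2E$ in
$S^2(R^2)$ has determinant $(ab)^3$, up to a unit. So the Gram determinant of $\xi$ on
$S^2E$ is a unit times $(ab)^6$. As $S^2E$ has rank three, the Gram determinant of $\eta$
is a unit. Hence $\eta$ is perfect.

Finally, there is an exact sequence
$$
0\longrightarrow E\longrightarrow R^2\longrightarrow R/aR\oplus R/bR
\longrightarrow R/(a,b,\theta)\longrightarrow 0,
$$
and $R/(a,b,\theta)=C/\fz_0$. By (\ref{classZero}), $[E]=2-2z$.
\end{proof}

\subsection{Murthy's Question for Surfaces}

\begin{theorem}\label{surfaces}
Let $k$ be an algebraically closed field of characteristic zero, and let $d\geq 6$. Let
$I\subseteq k[X_1,\ldots,X_d]$ be a local complete intersection ideal of height $n=d-2$.
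Then $\ara(I)=n$.
\end{theorem}

\begin{proof}
Put $\fr=\sqrt I$. The $R$-module $I/\fr I$ is projective of rank $n\geq 4$, and it is
admissible.

Let $P$ be any admissible module of rank $n$, and let $E\leadsto F$ have rank at most two.
The class $[P]-[E]$ has rank at least two, so $P\cong E\oplus G$ by (F1). By Lemma
\ref{thick}, there is an admissible module with class $[P]+[F]-[E]$.

Apply this first to $P=I/\fr I$, $E=(\det P)^{-1}$ and $F=E^{\otimes 2}$. We get an
admissible module $P'$ of rank $n$ with trivial determinant. Since $SK_0(R)$ is divisible,
$[P']=n+16z$ for some $z\in SK_0(R)$. By Proposition \ref{perfect} and Lemma \ref{apolar},
there are $E\leadsto F$ of rank two with $[E]=2-2z$ and $[F]=2-18z$. So there is an
admissible module with class $n$. By (F1), it is free.

Thus some ideal $J$ with $\sqrt J=\fr$ satisfies $\mu(J/\fr J)\leq n$. As $\fr/J$ is
nilpotent, $\mu(J/J^2)\leq n$. By (F4), $\ara(I)=\ara(J)\leq n$. The reverse inequality is
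Krull's height theorem.
\end{proof}

\subsection{What Remains Open}

\begin{remark}\label{closing}
We end with three comments.
\begin{enumerate}
\item Corollary \ref{lci} gives at most $d-2$ equations for every local complete
intersection of dimension at least three in $\BA^d_k$. Together with Theorem
\ref{surfaces}, this extends Lyubeznik's bound $d-2$, in its whole range, to
algebraically closed fields of characteristic zero.

\item We have not decided between $n$ and $n+1$ equations in Question \ref{murthy} when
$\dim X\geq 3$, for surfaces in $\BA^4$ and $\BA^5$, or for surfaces over fields that are
not algebraically closed. By Example \ref{sharp}, any argument for $n$ equations must use
a global property of the ambient space.

\item Theorem \ref{main} is a statement about affine schemes. Two skew lines in
$\mathbb P^4$ are locally defined by three equations. More generally, two disjoint planes
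in a projective space form a local complete intersection, but the affine cone over them
is not one at its vertex. So the theorem gives no bound in terms of the codimension for
the number of homogeneous equations of a smooth subvariety of $\mathbb P^d$. It would be
interesting to know whether such a bound exists.
\end{enumerate}
\end{remark}

\end{document}
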